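\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bP}{\mathbf{P}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\title{Abundance for varieties with Albanese fibers of general type
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

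\begin{document}

\maketitle

\begin{abstract}
We prove that the Kodaira dimension of a smooth projective variety in
characteristic $p>0$ equals its numerical Kodaira dimension if the canonical
divisor is big on the generic Albanese fiber.
The dimension and $p$ are arbitrary, the canonical divisor need not be nef,
and the geometric fibers may be singular or non-reduced.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let
$a: X \to A$ be a morphism from a smooth projective variety to an abelian
variety over $k$.
We say that $K_X$ is {\em big over} $A$ if it is big on the generic fiber of
$X \to a(X)$.
This is automatic when $a$ is generically finite onto its image.
We prove the non-vanishing conjecture and the abundance conjecture, in the form
$\kappa=\kappa_{\sigma}$ of \cite{Nakayama}, for such varieties:

\begin{Thm}\label{main}
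Let $X$ be a smooth projective variety over $k$ with a morphism
$a_0: X \to A_0$ to an abelian variety.
Assume that $K_X$ is big over $A_0$.

(1) We have $\kappa(X) \ge 0$, and
$\dim H^0(X,mK_X+H) = O(m^{\kappa(X)})$ as $m \to \infty$ for every
divisor $H$.
In particular $\kappa(X)=\kappa_{\sigma}(X)$.

(2) $X$ is birational to a projective variety on which an abelian variety of
dimension $\dim X-\kappa(X)$ acts with finite stabilizers.
\end{Thm}

The pseudo-effectivity of $K_X$ is part of the conclusion.

In characteristic $0$ the structure of varieties of maximal Albanese dimension
was found by Kawamata \cite{Kawamata}.
Abundance was proved by Fujino \cite{Fujino} in that case, and by Birkar and
Chen \cite{BC} when the fibers are of general type.
In characteristic $p$, Hacon, Patakfalvi and Zhang \cite{HPZ} proved that a
variety of maximal Albanese dimension with $\kappa=0$ is birational to an
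abelian variety; this is a special case of (2).
Zhang \cite{Zhang2} proved abundance for threefolds with non-trivial Albanese
map when $p>5$, using the minimal model program.
Albanese maps with arbitrarily singular fibers are studied in \cite{EP} and
\cite{FZ} when $-K_X$ is nef.

The proof of Theorem~\ref{main} also gives a case of the strong form of Iitaka's
conjecture, the form in which the generic fiber is used instead of the geometric
generic fiber:

\begin{Thm}\label{iitaka}
Let $f: X \to Y$ be a morphism of smooth projective varieties over $k$ with
$f_*\cO_X=\cO_Y$.
Assume that $Y$ has maximal Albanese dimension and that $K_X$ is big on the
generic fiber of $f$.
Then
\[
\kappa(X) \ge \dim X-\dim Y+\kappa(Y).
\]
\end{Thm}

Here $f$ may be inseparable.
In characteristic $0$ the inequality is due to Koll\'ar \cite{Kollar}.
In characteristic $p$ the strong form fails over general bases \cite{CEKZ}.
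Earlier positive results include those for separable fibrations of relative
dimension one \cite{CZ}, for threefolds \cite{Zhang1, Zhang2}, and under
conditions on the action of Frobenius \cite{Patakfalvi, Baudin}.

The argument runs as follows.
We choose the smallest abelian variety $A$ over which $K_X$ is big.
The non-vanishing loci of $mK_X$ in $\Pic^0(A)$ are then finite, and this bounds
from above the number of twisted pluricanonical forms on the \'etale covers of
$X$ induced from $A$ (Section~3).
The trace of Frobenius produces such forms uniformly on all these covers
(Section~2).
Comparing the two, we find a birational model of $X$ inside a homogeneous
projective bundle over $A$ whose equations also form a homogeneous bundle.
We show that the points of $\Pic^0(A)$ which occur differ by torsion points, and
the action of $A$ follows (Section~4).

We do not construct minimal models, and we do not treat the case where $K_X$ is
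not big on the generic Albanese fiber.

We use additive notation for line bundles when convenient, and we denote a
divisor on the target of a morphism and its pull-back by the same letter.
We write $h^0=\dim H^0$, and $\bP(E)$ is the space of rank one quotients of $E$.

\section{Sections produced by the trace of Frobenius}

In this section $\varphi: Y \to \bP^d$ is a surjective morphism from a normal
projective variety whose generic fiber $Y_{\eta}$ is regular.
We put $\Theta=\varphi^*\cO(1)$ and $\mathbf{K}=k(\bP^d)$.
For a divisor $D$ on $Y$ we set
\[
\Gamma(D)=H^0(Y_{\eta},D), \qquad
G(D)=\mathbf{K} \cdot H^0(Y,D) \subset \Gamma(D).
\]
We fix a trivialization of $\cO(1)$ at $\eta$.
Then $\Gamma(D+\Theta)=\Gamma(D)$ and $G(D) \subset G(D+\Theta)$.

The letter $v$ runs over the discrete valuations of $k(Y)$ which are trivial on
$\mathbf{K}$.
Each has a center on $Y_{\eta}$, so $v(s)$ and $v(J)$ are defined for a section
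$s$ of a line bundle and an ideal sheaf $J$ on $Y_{\eta}$.

Let $F$ be the absolute Frobenius morphism and $q=p^e$.
For a Cartier divisor $L$ we have the trace map
\[
\Tr^e: F^e_*\cO_Y(K_Y+qL) \to \cO_Y(K_Y+L).
\]
At a regular point with local ring $R$, the $R$-module $F^e_*R$ is free, and
$\Tr^e$ generates $\Hom_R(F^e_*R,R)$ as an $F^e_*R$-module.
In particular $\Tr^e$ is surjective there.

The next lemma combines the trace with Castelnuovo--Mumford regularity, following
Keeler \cite{Keeler} and Ejiri \cite{Ejiri}.

\begin{Lem}\label{trace}
Let $L$ be a Cartier divisor and $l$ a positive integer with
$U=H^0(Y,lL) \ne 0$.
Let $J \subset \cO_{Y_{\eta}}$ be the base ideal of $U$, and set
\[
M_j=\{s \in \Gamma(K_Y+jL) \mid v(s) \ge (j/l)\,v(J) \text{ for all } v\}.
\]
Then $\Tr^e(M_q) \subset G(K_Y+L+(d+1)\Theta)$ for all large $e$.
\end{Lem}

\begin{proof}
Let $\mu: Y' \to Y_{\eta}$ be the normalized blowing up of $J$, and write
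$J\cO_{Y'}=\cO_{Y'}(-D')$.
The divisor $l\mu^*L-D'$ is generated by $U$.
For $0 \le i<l$ we have
\[
\bigoplus_{j \ge 0} M_{jl+i} \subset
\bigoplus_{j \ge 0} H^0(Y',\mu^*(K_Y+iL)+j(l\mu^*L-D')).
\]
Hence $M=\bigoplus_{j \ge 0} M_j$ is finitely generated over
$\mathbf{K} \otimes_k \Sym U$.

Let $\cS=\cO_{\bP^d} \otimes_k \Sym U$.
Extending generators of $M$, we obtain a finitely generated graded
$\cS$-submodule $\cM \subset \bigoplus_j \varphi_*\cO_Y(K_Y+jL)$ with generic
stalk $M$.
It has a resolution whose terms are finite direct sums of modules
$\cS \otimes \cO(-b)$ with shifted gradings.
Only finitely many $b$ occur in the first $d$ terms.
Therefore there is an integer $b_0$ such that $H^i(\bP^d,\cM_j(t))=0$ for all
$i>0$, all $j$, and all $t \ge b_0$.
If $q \ge b_0$ and $1 \le i \le d$, then
\[
H^i(\bP^d,(F^e_*\cM_q)(d+1-i))=H^i(\bP^d,\cM_q(q(d+1-i)))=0.
\]
Thus $(F^e_*\cM_q)(d+1)$ is globally generated, and so is its image under
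$\Tr^e$ in $\varphi_*\cO_Y(K_Y+L+(d+1)\Theta)$.
\end{proof}

\begin{Cor}\label{degree}
Let $X$ be a smooth projective variety of dimension $N$.
If a subsystem of $\vert L \vert$ maps $X$ birationally onto a variety $Z$ of
degree $\delta$, then $h^0(X,K_X+(N+1)L) \ge \delta$.
\end{Cor}

\begin{proof}
Let $\mu: Y \to X$ be the normalization of the graph, and let
$\varphi: Y \to Z \to \bP^N$ be given by a finite linear projection.
Then $Y_{\eta}=\operatorname{Spec} k(Y)$ and
$\dim_{\mathbf{K}}\Gamma(K_Y)=\delta$.
Lemma~\ref{trace} for the zero divisor gives
$G(K_Y+(N+1)\Theta)=\Gamma(K_Y)$.
The assertion follows because $\vert \mu^*L-\Theta \vert \ne \emptyset$ and
$\mu_*\cO_Y(K_Y) \subset \cO_X(K_X)$.
\end{proof}

The point of the following proposition is that the twist $c$ does not depend on
the size of $H$ in the direction of the base.
In contrast to the generation theorems of \cite{Ejiri}, the canonical ring of
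$Y_{\eta}$ is not assumed to be finitely generated or Frobenius stable.
The induction in the proof is modeled on the one in Siu's proof of the invariance
of plurigenera \cite{Siu}.

\begin{Prop}\label{generation}
Assume that $Y$ is smooth of dimension $N$.
Let $H$ be an ample and base point free divisor, and $m_0$ a positive integer
such that $\Gamma(m_0K_Y-(N+2)H) \ne 0$.
Put $c=(m_0+1)(d+2)$.
Then there is a non-zero $t \in \Gamma((m_0+1)K_Y-H)$ such that
\[
t \cdot \Gamma(H) \subset G((m_0+1)K_Y+c\Theta).
\]
\end{Prop}

\begin{proof}
Write $K=K_Y$ and $B=(N+2)H$, and take $0 \ne \tau \in \Gamma(m_0K-B)$.
For a fixed divisor $D$, Serre vanishing and regularity with respect to $H$ show
that
\begin{equation}\label{free}
F^e_*\cO_Y(D+bH) \text{ is globally generated if } b-qN \text{ is large}.
\end{equation}

Let $L_m=mK+B+m(d+1)\Theta$, and let $J_m \subset \cO_{Y_{\eta}}$ be the base
ideal of $H^0(Y,L_m)$.
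We claim that
\begin{equation}\label{claim}
J_m \ne 0 \quad \text{and} \quad v(J_m) \le \frac{m}{m_0}\,v(\tau)
\text{ for all } v.
\end{equation}
This holds for $m=0$, since $B$ is free.
Assume it for $m$.
Let $e$ be large and $r=\lceil qm/m_0 \rceil$, and put
\[
D_e=(1+qm-rm_0)K+(q+r)B.
\]
For $u \in \Gamma(D_e)$ we have $\tau^ru \in \Gamma(K+qL_m)$ and
$v(\tau^ru) \ge q\,v(J_m)$.
Hence $\Tr^e(\tau^ru) \in G(L_{m+1})$ by Lemma~\ref{trace}.
The integer $1+qm-rm_0$ takes only finitely many values, so $F^e_*\cO_Y(D_e)$ is
globally generated by (\ref{free}).
It follows that the image of
\[
F^e_*\cO_{Y_{\eta}}(D_e) \to \cO_{Y_{\eta}}(L_{m+1}), \qquad
u \mapsto \Tr^e(\tau^ru)
\]
is contained in $J_{m+1}\cO_{Y_{\eta}}(L_{m+1})$.
In a local ring $R$ of $Y_{\eta}$, write $\tau^r=\sum_i f_i^qe_i$ for a basis
$\{e_i\}$ of $F^e_*R$.
Since $\Tr^e$ generates $\Hom_R(F^e_*R,R)$, all the $f_i$ belong to $J_{m+1}$.
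Therefore $J_{m+1} \ne 0$ and $q\,v(J_{m+1}) \le r\,v(\tau)$.
As $r/q \le (m+1)/m_0$ for $q \ge m_0$, this proves (\ref{claim}).

After multiplying $\tau$ by an element of $\mathbf{K}^*$, we may assume that it
is a global section of $m_0K-B+c'\Theta$ for some $c'$.
Take a positive multiple $m$ of $m_0$ with $m \ge c'$, and put
\[
L=m_0(K+(d+2)\Theta), \qquad l=1+m/m_0.
\]
Since $m(d+1)+c' \le (m+m_0)(d+2)$, we have $\tau \cdot G(L_m) \subset G(lL)$.
By (\ref{claim}), the base ideal $J$ of $H^0(Y,lL)$ is non-zero and satisfies
$v(J) \le l\,v(\tau)$.

Let $e$ be large.
By (\ref{free}) there is $w \in \Gamma(K+q(N+1)H)$ with $\Tr^e(w) \ne 0$.
For every $h \in \Gamma(H)$, Lemma~\ref{trace} gives
\[
\tau\,\Tr^e(w)\,h=\Tr^e(\tau^qwh^q) \in G(K+L+(d+1)\Theta).
\]
We can take $t=\tau\Tr^e(w)$.
\end{proof}

\section{Homogeneous vector bundles}

Let $A$ be an abelian variety of dimension $g$, $\hat A$ its dual, $\cP$ the
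Poincar\'e bundle, and $[n]$ the multiplication by $n$.
For a coherent sheaf $\cF$ on $A$ we consider the closed subset
\[
V^0(\cF)=\{P \in \Pic^0(A) \mid H^0(A,\cF \otimes P) \ne 0\}.
\]

A vector bundle $E$ is {\em homogeneous} if it is a successive extension of
elements of $\Pic^0(A)$.
This property is preserved by duals, symmetric powers and pull-backs by
homomorphisms, and it implies that $V^0(E)$ is finite.
We recall the following results of Mukai \cite{Mukai1, Mukai2}, which hold in
any characteristic.

\begin{enumerate}
\item A vector bundle is homogeneous if and only if its isomorphism class is
invariant under translations.
In particular $\phi_*\cO$ is homogeneous for any isogeny $\phi$.

\item A homogeneous bundle decomposes as $E=\bigoplus_P E_P$, where $E_P$ is a
successive extension of copies of $P \in \Pic^0(A)$.
Homomorphisms between homogeneous bundles respect these decompositions.

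\item The functor $\Phi(\cG)=Rp_{A*}(\cP \otimes p_{\hat A}^*\cG)$ is an
equivalence $D^b(\hat A) \to D^b(A)$.
Its composite with the analogous functor in the opposite direction is
$[-1]^*$ followed by the shift by $-g$, and
$\Phi \circ [n]^* \cong [n]_* \circ \Phi$.

\item The transform of an ample line bundle $N$ is a vector bundle whose
pull-back by the polarization isogeny of $N$ is a direct sum of copies of
$N^{-1}$.
\end{enumerate}

\begin{Lem}\label{continuous}
Let $\gamma: X \to A$ be a morphism from a projective variety, $\Theta$ an ample
divisor on $A$, and $L$ a Cartier divisor on $X$ such that $H^0(X,L+P) \ne 0$
for all $P \in \Pic^0(A)$.
Then $H^0(X,jL-\Theta) \ne 0$ for some $j>0$.
\end{Lem}

\begin{proof}
The line bundle $\cO_X(L) \otimes (\gamma \times 1)^*\cP$ on $X \times \hat A$
has a non-zero direct image on $\hat A$.
So it acquires a non-zero section after twisting by a sufficiently ample line
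bundle $N$ on $\hat A$.
Pushing forward to $X$, we get a non-zero homomorphism
$\gamma^*W \to \cO_X(L)$, where $W=\Phi(N)^{\vee}$.
The bundle $W$ is ample by (4), so $\Sym^jW \otimes \cO_A(-\Theta)$ is globally
generated for large $j$.
Since $\gamma^*\Sym^jW \to \cO_X(jL)$ is non-zero, the assertion follows.
\end{proof}

The next lemma uses the transform in the same way as the work of Jiang and
Pareschi \cite{JP} and Pareschi \cite{Pareschi}.
It requires no generic vanishing property of $\cF$.

\begin{Lem}\label{finite}
Let $\cF$ be a coherent sheaf on $A$ such that $V^0(\cF)$ is finite.
Then there are a homogeneous bundle $E$, possibly zero, and a homomorphism
$u: E \to \cF$ with the following property.
For every ample line bundle $\Theta$, the map
\[
H^0(A,[n]^*E \otimes \Theta) \to H^0(A,[n]^*\cF \otimes \Theta)
\]
is surjective for all large $n$.
In particular $h^0(A,[n]^*\cF \otimes \Theta)$ is a bounded function of $n$.
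\end{Lem}

\begin{proof}
Let $T$ be the derived dual of $Rp_{\hat A*}(\cP \otimes p_A^*\cF)$.
There are isomorphisms
\begin{equation}\label{represent}
H^0(A,\cF \otimes^L \Phi(\cG)) \cong \Hom(T,\cG),
\end{equation}
functorial in $\cG \in D^b(\hat A)$.
By cohomology and base change, $\cH^j(T)=0$ for $j>0$, and the fiber of
$\cT=\cH^0(T)$ at $P$ is dual to $H^0(A,\cF \otimes P)$.
Hence $\cT$ has finite length, and $E=\Phi(\cT)^{\vee}$ is a homogeneous bundle.
Let $u$ correspond under (\ref{represent}) to the natural morphism $T \to \cT$.

By (3) and (4) we can write $\Theta \cong \Phi(W^{\vee}[g])$, where $W$ is a
vector bundle and $\phi^*W$ is a direct sum of copies of an ample line bundle
$\Theta'$ for some isogeny $\phi: A \to \hat A$.
Put $W_n=[n]^*W$.
Then $[n]_*\Theta \cong \Phi(W_n^{\vee}[g])$.

We claim that, for a fixed coherent sheaf $\cH$ on $\hat A$ and large $n$,
\[
H^i(\hat A,\cH \otimes W_n \otimes P)=0
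\quad \text{for all } i>0 \text{ and } P \in \Pic^0(\hat A).
\]
Since $[n]^*\Theta'$ is numerically equivalent to $n^2\Theta'$, Fujita's vanishing
theorem \cite{Fujita} gives this vanishing after pull-back by $\phi$, that is,
after tensoring with $\phi_*\cO_A$.
There is an exact sequence $0 \to Q \to \phi_*\cO_A \to P_1 \to 0$ with $Q$
homogeneous and $P_1 \in \Pic^0(\hat A)$.
The claim follows by descending induction on $i$.

Applying the claim to the sheaves $\cH^j(T)$, we see that
$H^0(T \otimes W_n) \to H^0(\cT \otimes W_n)$ is bijective for large $n$.
By Serre duality, every morphism $T \to W_n^{\vee}[g]$ factors through $\cT$.
By (\ref{represent}), this says that every section of $\cF \otimes [n]_*\Theta$
is the image under $u$ of a section of $E \otimes [n]_*\Theta$.
The projection formula gives the surjectivity.
Finally, $h^0([n]^*E \otimes \Theta)=\rank E \cdot h^0(\Theta)$.
\end{proof}

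\begin{Lem}\label{invariant}
Let $b: Y \to A$ be a morphism from a smooth projective variety and $n$ a
positive integer.
Assume that $A \times Y$ has a birational automorphism lying over the
automorphism $\sigma(x,y)=(x,y+nx)$ of $A \times A$.
Then $[n]^*b_*\cO_Y(mK_Y)$ is a trivial vector bundle for every $m \ge 0$.
\end{Lem}

\begin{proof}
Put $\cE=b_*\cO_Y(mK_Y)$.
Then $(1 \times b)_*\cO(mK_{A \times Y}) \cong p_2^*\cE$.
A birational automorphism of the smooth projective variety $A \times Y$ and its
inverse are defined in codimension $1$, so we can pull back pluricanonical forms
over any open subset of $A \times A$.
This gives $\sigma^*p_2^*\cE \cong p_2^*\cE$.
Restricting to $A \times \{0\}$, we obtain
$[n]^*\cE \cong (\cE \otimes k(0)) \otimes_k \cO_A$.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $N=\dim X$ and $K=K_X$.
Among all homomorphisms of abelian varieties $A_0 \to A$ such that $K$ is big
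over $A$, we choose one with $g=\dim A$ minimal.
Let $a: X \to A$ be the composite morphism and $\cE_m=a_*\cO_X(mK)$.
If $g=0$, then $K$ is big and there is nothing to prove.
We assume $g>0$, and fix a very ample divisor $\Theta$ on $A$.
By Kodaira's lemma on the generic fiber, for every divisor $H$ on $X$ there are
positive integers $m_1,c_1$ such that
\begin{equation}\label{kodaira}
H^0(X,m_1K+c_1\Theta-H) \ne 0.
\end{equation}

\medskip

{\em Step 1. The set $V^0(\cE_m)$ is finite for every $m>0$.}

Suppose that it contains an irreducible curve, and let $P_0$ be a point of this
curve.
For large $j$, the sums of $j$ points of the curve fill up $jP_0+\hat C$, where
$\hat C \subset \hat A$ is a non-zero abelian subvariety.
Let $A \to C$ be the dual surjection.
Multiplying sections, we get $H^0(X,jmK+jP_0+P) \ne 0$ for all $P \in \Pic^0(C)$.
By Lemma~\ref{continuous}, $K-\epsilon\Theta_C$ is pseudo-effective for an ample
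divisor $\Theta_C$ on $C$ and some rational number $\epsilon>0$.

Choose $A \to A'$ such that $A \to C \times A'$ is an isogeny, and an ample
divisor $\Theta'$ on $A'$.
The divisor $K+b(\Theta_C+\Theta')$ is big for large $b$.
Adding $(b/\epsilon)(K-\epsilon\Theta_C)$, we find that
$(1+b/\epsilon)K+b\Theta'$ is big.
Then $K$ is big over $A'$, contrary to the minimality of $g$.

\medskip

{\em Step 2. $X$ is birational over $A$ to a subvariety $Z \subset \bP(E)$ for a
homogeneous bundle $E$.}

Fix a very ample divisor $H$ on $X$, and $m_0>0$ such that $m_0K-(N+2)H$ has a
non-zero section on the generic fiber of $X \to a(X)$.
Put $d=\dim a(X)$, $m=m_0+1$ and $c=m(d+2)$.
Let $u: E \to \cE_m$ be given by Lemma~\ref{finite}.

For $n$ prime to $p$, let $a_n: X_n \to A$ be the base change of $a$ by $[n]$.
It is a finite \'etale cover of $X$, possibly disconnected.
On $X_n$, the divisors $K$ and $H$ are pulled back from $X$, while $\Theta$ is
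pulled back by $a_n$.
We have $a_{n*}\cO_{X_n}(jK)=[n]^*\cE_j$.
Thus, for large $n$, every section of $mK+c\Theta$ on $X_n$ comes from a section
of $[n]^*E \otimes \cO_A(c\Theta)$.
We fix such an $n$ for the rest of this step.

Let $Y$ be a connected component of $X_n$.
Suitable $d+1$ sections of $\Theta$ give a finite surjective morphism
$a_n(Y) \to \bP^d$.
We apply Proposition~\ref{generation} to $Y \to \bP^d$.
It shows that $H^0(Y,mK+c\Theta) \ne 0$, and that the ratios of these sections
generate over $k(a_n(Y))$ a field which contains all ratios of elements of
$H^0(X,H)$.
This field contains $k(X)$ and $k(a_n(Y))$, so it is $k(Y)$.

In particular the homomorphism $a^*E \to \cO_X(mK)$ is non-zero.
It defines a rational map $X \dashrightarrow \bP(E)$ over $A$.
Let $Z$ be the closure of its image, and $Z_n \subset \bP([n]^*E)$ the base
change of $Z$, which is reduced.
We have just seen that each component of $X_n$ maps birationally onto a component
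of $Z_n$.
Different components have different images, because there are sections of
$mK+c\Theta$ which are non-zero on a given component and zero on all the others.
Therefore $X_n \dashrightarrow Z_n$ is birational.
It is a finite \'etale base change of $X \dashrightarrow Z$, so the latter map is
birational too.

\medskip

{\em Step 3. There are $\delta>0$, a homogeneous bundle $E'$ and a homomorphism
$w: E' \to \Sym^{\delta}E$ whose zero locus in $\bP(E)$ is $Z$ as a set.}

Let $n$ be any positive integer prime to $p$.
By regularity, $[n]^*E \otimes \cO_A((g+1)\Theta)$ is globally generated.
Hence $\xi+b\Theta$ is very ample on $\bP([n]^*E)$, where $\xi$ is the
tautological divisor and $b=g+2$.
Applying Corollary~\ref{degree} to each component of $X_n$, we see that the
degree of $Z_n$ with respect to $\xi+b\Theta$ is at most
\[
h^0(X_n,K+(N+1)(mK+b\Theta))
=h^0(A,[n]^*\cE_{1+(N+1)m} \otimes \cO_A((N+1)b\Theta)).
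\]
By Step~1 and Lemma~\ref{finite}, this is bounded by an integer $\delta$
independent of $n$.

A reduced equidimensional subscheme of degree at most $\delta$ in a projective
space is cut out as a set by forms of degree $\delta$, as one sees by taking
cones over it (cf. \cite{Mumford}).
Let $\cI \subset \Sym^{\delta}E$ be the subsheaf of forms which vanish on $Z$.
It follows that $Z_n$ is cut out as a set in $\bP([n]^*E)$ by
\[
H^0(A,[n]^*\cI \otimes \cO_A(b\delta\Theta)).
\]
The set $V^0(\cI) \subset V^0(\Sym^{\delta}E)$ is finite.
Let $E' \to \cI$ be given by Lemma~\ref{finite}, and let $w$ be the induced
homomorphism to $\Sym^{\delta}E$.
For large $n$ all the above sections come from $E'$, so the zero locus of
$[n]^*w$ is $Z_n$.
Hence the zero locus of $w$ is $Z$.

\medskip

{\em Step 4. We may assume that $E_P=E'_P=0$ unless $P$ is a torsion point.}

Let $\Lambda \subset \Pic^0(A)$ be the subgroup generated by the finitely many
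$P$ with $E_P \ne 0$ or $E'_P \ne 0$.
Choose a homomorphism $\lambda: \Lambda \to \mathbf{Z}$ which takes different
values at any two of these $P$ whose difference is not torsion.
Let $\mathbf{G}_m$ act on $E_P$ and $E'_P$ with weight $\lambda(P)$.
Then it acts on $(\Sym^{\delta}E)_P$ with weight $\lambda(P)$.
So $w$ is equivariant and $Z$ is stable.

Suppose that the action on $Z$ is non-trivial.
The coordinate ring of a stable affine open subset of $Z$ is a domain with a
non-trivial $\mathbf{Z}$-grading, so $k(Z)$ is a rational function field in one
variable over a subfield.
Hence there is a birational morphism $S \times \bP^1 \to X$ for some smooth
variety $S$, not necessarily complete.
Pulling back canonical forms, we see that $K$ has degree at most $-2$ on a
general curve $\{s\} \times \bP^1$.
On the other hand $a^*E$ is trivial on this curve, since it is contracted by $a$.
Then $a^*E \to \cO_X(mK)$ vanishes, contrary to Step~2.

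Therefore $Z$ is fixed pointwise.
Being irreducible, it lies in the projective bundle of a single weight space
of $E$.
We replace $E$ by this direct summand, and compose $w$ with the projection.
Now all the $P$ with $E_P \ne 0$ differ from one of them, say $P_0$, by torsion
points.
We twist $E$ by $P_0^{-1}$ and $E'$ by $P_0^{-\delta}$, which changes neither
$\bP(E)$ nor $Z$.
The summands $E'_P$ with $P$ not torsion are then killed by $w$, and we discard
them.

\medskip

{\em Step 5. The action of $A$.}

There is a positive integer $n$, in general divisible by $p$, such that $[n]^*E$
and $[n]^*E'$ are trivial (cf. \cite{HPZ}).
Indeed, we first trivialize the torsion line bundles, and then split the
extensions one after another, using the fact that $[p]^*$ is zero on
$H^1(A,\cO_A)$.

Write $[n]^*E=V \otimes \cO_A$ and $[n]^*E'=V' \otimes \cO_A$.
The spaces of global sections $V$ and $V'$ are representations of the group
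scheme $A[n]$, and $[n]^*w$ is given by an equivariant linear map
$V' \to \Sym^{\delta}V$.
Let $Z_0 \subset \bP(V)$ be its zero scheme.
By descent, $\bP(E)=(A \times \bP(V))/A[n]$, and the zero scheme of $w$ is
$(A \times Z_0)/A[n]$.
Translations on the first factor define an action of $A$ on this scheme, hence on
its reduction $Z$.
The projection $\pi: Z \to A$ satisfies
\begin{equation}\label{equivariant}
\pi(x \cdot z)=\pi(z)+nx.
\end{equation}
So the stabilizers are finite and $a$ is surjective.

\medskip

{\em Step 6. We have $\kappa(X)=N-g$, and (1) holds.}

The action gives a birational automorphism $\alpha(x,z)=(x,x \cdot z)$ of
$A \times X$.
By (\ref{equivariant}) and Lemma~\ref{invariant}, $[n]^*\cE_j$ is a trivial
bundle for every $j \ge 0$.
Let $\rho_j$ be its rank.
Since $K$ is big on the generic fiber of $a$, the number $\rho_j$ is bounded
above and below by positive multiples of $j^{N-g}$ for large $j$.

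The bundle $[n]_*\cO_A$ is a successive extension of $n^{2g}$ elements
$P \in \Pic^0(A)$.
Each of them has a non-zero homomorphism to $[n]_*\cO_A$, so $[n]^*P=P^n$ is
trivial.
Since $h^0(\cE_j \otimes [n]_*\cO_A)=\rho_j$, one of them satisfies
$h^0(X,jK+P) \ge \rho_j/n^{2g}$.
Multiplying by the $(n-1)$-st power of a non-zero section of $jK+P$, we get
\[
h^0(X,njK) \ge \rho_j/n^{2g}.
\]
Therefore $\kappa(X) \ge N-g \ge 0$.

Conversely, let $H$ be any divisor and take $m_1,c_1$ as in (\ref{kodaira}).
Then
\[
h^0(X,jK+H) \le h^0(A,\cE_{j+m_1} \otimes \cO_A(c_1\Theta))
\le \rho_{j+m_1}\,h^0(A,c_1[n]^*\Theta),
\]
and the right hand side is $O(j^{N-g})$.
This proves $\kappa(X)=N-g$ and (1).
Together with Step~5 it proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{iitaka}]
Let $b_0: Y \to A_0$ be the Albanese morphism and $a_0=b_0 \circ f$.
Since $b_0$ is generically finite onto its image, $K_X$ is big over $A_0$.
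We take $A$, $g$, $n$ and $\alpha$ from the preceding proof, so that
$\kappa(X)=\dim X-g$.
The induced morphism $b: Y \to A$ is surjective.

The rational map $(x,z) \mapsto a_0(x \cdot z)$ from the smooth variety
$A \times X$ to $A_0$ is a morphism.
By the rigidity lemma it has the form $h(x)+a_0(z)$ for a homomorphism
$h: A \to A_0$.
Thus $\alpha$ lies over an automorphism of $A \times A_0$, and it preserves the
subfield $k(A \times a_0(X))$ of $k(A \times X)$.
It also preserves the algebraic closure of this subfield in $k(A \times X)$,
which is $k(A \times Y)$ because $f_*\cO_X=\cO_Y$.
Hence $\alpha$ descends to a birational automorphism of $A \times Y$, and
Lemma~\ref{invariant} applies to $b$.
We obtain
\[
h^0(Y,jK_Y) \le h^0(A,[n]^*b_*\cO_Y(jK_Y))
=\rank b_*\cO_Y(jK_Y)=O(j^{\dim Y-g}).
\]
Therefore $\kappa(Y) \le \dim Y-g=\kappa(X)-(\dim X-\dim Y)$.
\end{proof}

Finally, numerically trivial twists cannot raise the Kodaira dimension.
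In characteristic $0$ this is a theorem of Campana, Koziarz and P\u{a}un
\cite{CKP}.

\begin{Cor}
Let $X$ be as in Theorem~\ref{main} and $L$ a numerically trivial divisor.
Then $\kappa(X,K_X+L) \le \kappa(X)$.
\end{Cor}

\begin{proof}
By Fujita's vanishing theorem there is an ample divisor $H$ such that
$h^0(X,H-mL)=\chi(X,H)>0$ for all $m$.
Then $h^0(X,m(K_X+L)) \le h^0(X,mK_X+H)=O(m^{\kappa(X)})$.
\end{proof}

\end{document}
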